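\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Exotic models for $ko$ and $\tmf$]{Exotic models for modules over real $K$-theory and topological modular forms}
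\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A ring spectrum is rigid if the triangulated category of its modules has only one model. We show that $ko$, $ku$, $\tmf$ and their periodic versions are not rigid, either integrally or at any prime. This answers the rigidity question for $ko_{(2)}$, where no algebraic model exists. In each case we construct infinitely many commutative ring spectra whose $\infty$-categories of modules are pairwise inequivalent, but whose derived categories are equivalent as tensor triangulated categories. The main step is a finite determinacy theorem for ring spectra of finite global dimension.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The derived category $D(R)$ of a ring spectrum $R$ is the homotopy category of the stable $\infty$-category $\Mod(R)$ of $R$-modules. Its triangulation records the Toda brackets of $R$, and sometimes these are enough to recover $\Mod(R)$. In that case $R$ is called \emph{rigid}. Schwede proved that the sphere spectrum is rigid \cite{Sc}, and Roitzheim proved the same for the $K$-local sphere at the prime $2$ \cite{Ro}.

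The standard examples of non-rigid ring spectra come from algebra. If $\pi_*R$ is sparse enough compared with its global dimension, then $D(R)$ also has an algebraic model. This goes back to Bousfield \cite{Bo} and Franke \cite{Fr}, and it was developed by Patchkoria \cite{Pa} and by Patchkoria and Pstr\k{a}gowski \cite{PP}. Barkan obtained monoidal equivalences of this kind at large primes \cite{Ba}.

These methods cannot apply to $ko$, $KO$ or $\tmf$ at the prime $2$, since the Hopf map obstructs any algebraic model (Remark \ref{eta}). The Hopf map is also what drives the rigidity theorems above, so one may expect these spectra to be rigid. Hutschenreuter proved rigidity for suitable Postnikov sections of the $p$-local sphere and studied the question for $ko_{(2)}$ \cite{Hu}. To our knowledge it has remained open for $ko_{(2)}$, $KO_{(2)}$ and $\tmf_{(2)}$.

We show that the answer is negative, and that it stays negative if the smash product is taken into account (Theorem \ref{main}). The argument is the same for real and complex $K$-theory and for topological modular forms, and it does not depend on the prime.

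The exotic models are categories of modules over \emph{forms} of $R$, obtained by twisting the Frobenius automorphism of the spherical Witt vectors with an Adams operation. Forms of $K$-theory are due to Morava \cite{Mo}, and Lawson and Naumann realized them as commutative ring spectra \cite{LN}. They are distinguished by a $p$-adic unit. The new point is that the derived category sees this unit only to finite precision.

This has two ingredients. First, under finiteness hypotheses, the tensor triangulated category $D(R)$ depends only on the ring $\pi_*R$ and on one Postnikov section of $R$ (Theorem \ref{det}). Second, any given Postnikov section of $R$ is shared by infinitely many forms (Theorem \ref{post}). The first ingredient uses a truncated filtered model of $R$. Such models are closely related to the stems of Baues and Blanc \cite{BB} and to the potential stages of Goerss--Hopkins theory \cite{PV}. The idea that a finite stage suffices when the homological dimension is finite underlies \cite{PP} as well.

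The first four sections contain the statements and the constructions. The longer proofs are collected in the last four.

\section{Rigidity and global dimension}\label{s1}

We work with $\infty$-categories as in \cite{HA}. A \emph{commutative ring spectrum} is an $E_\infty$-ring, and $\tau_{\le n}$ is the Postnikov truncation. For such an $R$ the category $D(R)$ is tensor triangulated. A \emph{tensor triangulated equivalence} is an exact equivalence which is also symmetric monoidal.

\begin{defn}
A ring spectrum $R$ is \emph{rigid} if every presentable stable $\infty$-category whose homotopy category is triangulated equivalent to $D(R)$ is equivalent to $\Mod(R)$.
\end{defn}

\begin{thm}\label{main}
Let $p$ be a prime and let $\Lambda\subset\Z_{(p)}$ be a subring. Let $Q$ be the localization with coefficients in $\Lambda$ of one of
$$ku,\quad ko,\quad \tmf,\quad KU,\quad KO,\quad \TMF.$$
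There are commutative ring spectra $Q=Q_0,Q_1,Q_2,\dots$ such that:
\begin{enumerate}
\item there is a tensor triangulated equivalence $D(Q)\simeq D(Q_i)$ for every $i$;
\item the $\infty$-categories $\Mod(Q_i)$ are pairwise inequivalent.
\end{enumerate}
In particular $Q$ is not rigid.
\end{thm}

The proof is completed in Section \ref{s8}. Quillen equivalences induce equivalences of $\infty$-categories, so the theorem also settles the question in its formulation with model categories.

\begin{rem}\label{eta}
Let $Q$ be $ko_{(2)}$, $KO_{(2)}$ or $\tmf_{(2)}$. Toda's relation $\eta^2\in\langle 2,\eta,2\rangle$ gives $\pi_2(Q/2)\cong\Z/4$. In an algebraic triangulated category the cone of multiplication by $2$ is annihilated by $2$. Hence $D(Q)$ has no algebraic model.
\end{rem}

An $R$-module is \emph{free} if it is a sum of suspensions of $R$. It has \emph{level} $\le n$ if it is a retract of a module with a finite filtration having $n$ free quotients. Following Hovey and Lockridge \cite{HL} we write $\dim R\le g$ if every $R$-module has level $\le g+1$. We use three standard facts, compare \cite{Ch,HL}.
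\begin{itemize}
\item Level is subadditive in cofiber sequences.
\item Let $R\to E$ be a map of ring spectra such that $E$ has level $\le a$ over $R$. Then an $E$-module of level $\le b$ has level $\le ab$ over $R$.
\item $\dim R$ is at most the graded global dimension of $\pi_*R$.
\end{itemize}

\begin{thm}\label{det}
Let $R$ be a connective commutative ring spectrum with $\dim R\le g$. Assume that $\pi_0R=\Lambda$ is a subring of $\Q$ and that $\pi_*R$ is a finitely generated $\Lambda$-algebra. Then the following holds for all large $N$.

Let $R'$ be a commutative ring spectrum with $\dim R'\le g$ and with $\pi_*R'\cong\pi_*R$ as graded rings. Let $f\colon\tau_{\le N}R\simeq\tau_{\le N}R'$ be an equivalence of commutative ring spectra. Then there is a tensor triangulated equivalence $D(R)\simeq D(R')$ which induces $f_*$ on $\pi_n$ for $n\le N$.
\end{thm}

This is the conjunction of Theorems \ref{rec} and \ref{fin} below.

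\section{Truncated models of ring spectra}\label{s2}

A \emph{filtered spectrum} $X$ is a diagram $\cdots\to X^{w+1}\to X^w\to\cdots$ indexed by the \emph{weights} $w\in\Z$. Filtered spectra form a symmetric monoidal $\infty$-category under Day convolution $\otimes$, with unit $\mathbf 1$. We put $X(k)^w=X^{w-k}$, so that the structure maps define a natural map
$$t\colon X(-1)\To X.$$
The \emph{realization} $|X|$ is the colimit of the diagram. It is exact and symmetric monoidal, and it takes $t$ to an equivalence, by which we identify $|X(k)|$ with $|X|$.

We use the diagonal $t$-structure, whose homotopy objects are the graded abelian groups
$$H_sX=(\pi_{w+s}X^w)_{w\in\Z}.$$
Thus a filtered spectrum is \emph{$n$-connective} if $H_sX=0$ for $s<n$. This $t$-structure is compatible with $\otimes$. The truncation $P_mX$, which kills $H_s$ for $s>m$, has $\tau_{\le w+m}X^w$ in weight $w$.

A commutative ring spectrum $R$ gives a connective commutative algebra $\nu R$ in filtered spectra, with
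$$(\nu R)^w=\tau_{\ge w}R,\qquad H_0\nu R=\pi_*R,\qquad |\nu R|=R.$$
For $s\ge0$ the map $t^s$ identifies $H_0\nu R$ with $H_s\nu R$, up to a shift of weights.

\begin{defn}
The \emph{model of order $m$} of $R$ is the commutative algebra $S_mR=P_m\nu R$ in filtered spectra.
\end{defn}

The model of order $0$ is the ring $\pi_*R$. In general $S_mR$ retains every window of $m+1$ consecutive homotopy groups of $R$, together with the products between these windows.

\begin{thm}\label{rec}
Let $R$ and $R'$ be commutative ring spectra with $\dim R,\dim R'\le g$, and let $m=12g+3$. An equivalence of commutative algebras $S_mR\simeq S_mR'$ gives rise to a tensor triangulated equivalence $D(R)\simeq D(R')$. Both induce the same isomorphism $\pi_*R\cong\pi_*R'$.
\end{thm}

\begin{thm}\label{fin}
Let $R$ be a connective commutative ring spectrum such that $\pi_0R=\Lambda\subset\Q$ and $\pi_*R$ is a finitely generated $\Lambda$-algebra. Given $m$, the following holds for all large $N$. If $R'$ is a commutative ring spectrum with $\pi_*R'\cong\pi_*R$ as graded rings, and $f\colon\tau_{\le N}R\simeq\tau_{\le N}R'$ is an equivalence of commutative ring spectra, then there is an equivalence $S_mR\simeq S_mR'$ which induces $f_*$ on $\pi_n$ for $n\le N$.
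\end{thm}

The proofs occupy Sections \ref{s5} and \ref{s6}.

\section{Forms of commutative ring spectra}\label{s3}

Fix a prime $p$. Let $W$ be the ring of Witt vectors of $\bar\F_p$, let $\Sp_p$ be the $p$-complete sphere, and let $\Sp_W$ be the spherical Witt vectors of $\bar\F_p$ \cite[Example 5.2.7]{Ell}. This is a $p$-complete commutative ring spectrum with $\pi_*\Sp_W=\pi_*\Sp\otimes W$. It has an automorphism $F$ which induces the Frobenius of $W$. For $R$ connective of finite type we write $\hat R=R\wedge\Sp_p$ for the $p$-completion, and $R_W=R\wedge\Sp_W$.

\begin{defn}\label{adm}
A connective commutative ring spectrum $R$ with $\pi_0R=\Lambda\subset\Z_{(p)}$ is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item $\pi_*R$ is a finitely generated $\Lambda$-algebra, and $\pi_*R\otimes\Q$ is polynomial on elements $x_i\in\pi_{d_i}R$, $1\le i\le r$, of positive even degree.
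\item $\dim R$ and $\dim R_W$ are finite.
\item For some integer $\ell>1$ prime to $p$, the commutative ring spectrum $\hat R$ has an automorphism which acts on each $\pi_{2n}\hat R\otimes\Q$ by $\ell^n$.
\item $KU_0R$ is torsion free.
\end{enumerate}
\end{defn}

Let $R$ be admissible. The square of the automorphism in (3) agrees, modulo torsion, with the central automorphism of the graded ring $\pi_*\hat R$ which is multiplication by $\ell^n$ in degree $n$. By (1) only finitely many automorphisms of $\pi_*\hat R$ are the identity modulo torsion. Passing to a further power we obtain an automorphism $\psi$ of $\hat R$ and an integer $c>1$ prime to $p$ with
$$\psi_*(y)=c^ny\qquad\text{for all }y\in\pi_n\hat R.$$
We regard $\psi$ and $F$ as commuting automorphisms of $R_W=\hat R\wedge_{\Sp_p}\Sp_W$. For $j\ge0$ we define the commutative $\Sp_p$-algebra
$$\hat R_j=(R_W)^{h(\psi^jF)}$$
as the homotopy equalizer of $\psi^jF$ and the identity.

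Choose $u\in W^\times$ with $F(u)=cu$. Multiplication by $u^{-jn}$ conjugates $F$ into $\psi^jF$ on $\pi_nR_W=\pi_n\hat R\otimes_{\Z_p}W$. Since $F-1$ is surjective on $W$ with kernel $\Z_p$, the map $\psi^jF-1$ is surjective on homotopy groups, and there is a ring isomorphism
\begin{equation}\label{theta}
\theta_j\colon\pi_*\hat R\cong\pi_*\hat R_j\subset\pi_*R_W,\qquad \theta_j(y)=u^{-jn}y\quad(y\in\pi_n\hat R).
\end{equation}
In particular $\hat R_0\simeq\hat R$. Moreover the canonical map $\hat R_j\to R_W$ extends to an equivalence of $\Sp_W$-algebras
\begin{equation}\label{eps}
\epsilon_j\colon\hat R_j\wedge_{\Sp_p}\Sp_W\simeq R_W,\qquad \epsilon_j(1\wedge F)\simeq\psi^jF\epsilon_j.
\end{equation}

Let $T$ be the free commutative $\Sp_p$-algebra on generators of degrees $d_1,\dots,d_r$. The elements $\theta_j(x_i)$ make $\hat R_j$ a $T$-algebra. The map $T\to\hat R_j$ is an equivalence after inverting $p$. This provides maps from $\hat R_j$ and from $R[1/p]$ to $T[1/p]$.

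\begin{defn}
The \emph{$j$-th form} of $R$ is the pullback of commutative ring spectra
$$R_j=\hat R_j\times_{T[1/p]}R[1/p].$$
\end{defn}

\begin{prop}\label{forms}
We have $R_0\simeq R$. For every $j$ there is a ring isomorphism $\pi_*R_j\cong\pi_*R$, and $R_j\wedge\Sp_p\simeq\hat R_j$ and $R_j[1/p]\simeq R[1/p]$. Moreover $\dim R_j$ is bounded independently of $j$.
\end{prop}

\begin{proof}
For $j=0$ the pullback is the arithmetic square of $R$, whose Mayer--Vietoris sequence breaks into short exact sequences. The isomorphism $\theta_j$ is compatible with the maps to $\pi_*T[1/p]$. Hence it identifies the Mayer--Vietoris sequence for $j$ with that for $0$. This gives all but the last claim.

Any $R_j$-module $M$ is the fiber of
$$(M\wedge\Sp_p)\vee M[1/p]\To M\wedge\Sp_p[1/p].$$
The inclusion $\Z_p\subset W$ splits additively, so the Moore spectrum $\Sp_p$ is a retract of $\Sp_W$. Thus each of the three modules displayed is a retract of a module over $R_j\wedge\Sp_W\simeq R_W$ or over $R_j[1/p]\simeq R[1/p]$. These two rings have finite dimension. They have level $\le2$ over $R_j$, since a Moore spectrum is the cofiber of a map between wedges of spheres. Therefore the level of $M$ is bounded independently of $M$ and $j$.
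\end{proof}

\begin{thm}\label{post}
Let $R$ be admissible and let $N\ge d_1,\dots,d_r$. There is an $e\ge1$ such that, for every multiple $j$ of $e$, there is an equivalence of commutative ring spectra
$$\tau_{\le N}R\simeq\tau_{\le N}R_j$$
compatible with the maps to $\tau_{\le N}R[1/p]$.
\end{thm}

The proof is given in Section \ref{s7}.

\section{Unit roots of commutative ring spectra}\label{s4}

For a commutative ring spectrum $Q$ let $\X(Q)$ be the set of ring homomorphisms $KU_0Q\to\bar\F_p$. The $p$-adic Adams operations $\Psi^\lambda$ of $K$-theory act on $KU_0Q/p$, so $\Z_p^\times$ acts on $\X(Q)$ by $\lambda x=x\Psi^\lambda$. This action commutes with composition with the Frobenius $\sigma$ of $\bar\F_p$.

\begin{defn}
The set of \emph{unit roots} of $Q$ is
$$\U(Q)=\{\lambda\in\Z_p^\times : \sigma x=\lambda x\text{ for some }x\in\X(Q)\}.$$
\end{defn}

\begin{lem}\label{morita}
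If $\Mod(Q)\simeq\Mod(Q')$ as $\infty$-categories, then $\U(Q)=\U(Q')$.
\end{lem}

\begin{proof}
As an associative ring spectrum, $Q'$ is the endomorphism ring of some $Q$-module. Since $Q$ is commutative, this endomorphism ring is a $Q$-algebra. So there is a map of ring spectra $Q\to Q'$. It induces a map $\X(Q')\to\X(Q)$ commuting with $\sigma$ and with $\Z_p^\times$, whence $\U(Q')\subset\U(Q)$. The other inclusion follows by symmetry.
\end{proof}

\begin{prop}\label{roots}
Let $R$ be admissible. Let $b\in\pi_{2n}R$ and $b_j\in\pi_{2n}R_j$ have the same image in $\pi_{2n}R[1/p]\otimes\Q$. Then
$$\U(R_j[b_j^{-1}])=c^{2j}\,\U(R[b^{-1}]).$$
\end{prop}

\begin{proof}
For any $Q$ we may identify $\X(Q)$ with the set of $W$-algebra homomorphisms from $KU_0(Q\wedge\Sp_W)=KU_0Q\otimes W$ to $\bar\F_p$. Frobenius then acts by $x\mapsto\sigma x(1\wedge F)^{-1}$. Hence (\ref{eps}) gives a $\Z_p^\times$-equivariant bijection $\X(R_j)\cong\X(R)$. Under it, the Frobenius of $\X(R_j)$ becomes $x\mapsto\sigma x\psi^{-j}$.

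The group $KU_0\hat R$ is torsion free, so it embeds in $\bigoplus_k\pi_{-2k}KU\otimes\pi_{2k}\hat R\otimes\Q$. On the $k$-th summand $\psi$ acts by $c^{2k}$ and $\Psi^{c^2}$ acts by $c^{-2k}$. So $\psi^{-1}=\Psi^{c^2}$ on $KU_0\hat R$, and the Frobenius of $\X(R_j)$ becomes $c^{2j}\sigma$.

Finally, $\X(R[b^{-1}])\subset\X(R)$ consists of the homomorphisms which do not kill the image of $b$ in $KU_{2n}R\cong KU_0R$. In $\pi_*R_W$ the elements $b_j$ and $u^{-2jn}b$ differ by torsion, so they have the same image in $KU_*R_W$. Thus the bijection takes $\X(R_j[b_j^{-1}])$ onto $\X(R[b^{-1}])$.
\end{proof}

\section{Proof of Theorem \ref{rec}}\label{s5}

Let $A$ be a connective commutative algebra in filtered spectra. We write $[X,Y]$ for homotopy classes of $A$-module maps. An $A$-module is \emph{free} if it is a sum of modules $\Sigma^wA(w)$, $w\in\Z$. Note that
$$[\Sigma^{s+w}A(w),Y]=\pi_{s+w}Y^w$$
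is the weight $w$ part of $H_sY$.

Let $\C_a(A)$ be the full subcategory of the homotopy category of $A$-modules on those $X$ which have a filtration
$$0=X_{-1}\to X_0\to\cdots\to X_a=X$$
such that each $X_i/X_{i-1}$ is the $i$-fold suspension of a free module. Then
\begin{equation}\label{van}
[X,Y]=0\quad\text{if $X\in\C_a(A)$ and $Y$ is $(a+1)$-connective.}
\end{equation}
The following properties are immediate, the last one by cellular approximation.
\begin{itemize}
\item $\C_a\otimes\C_b\subset\C_{a+b}$.
\item If $X\in\C_a$ and $k\ge0$, then $X(-k)$ is $k$-connective and lies in $\C_{a+k}$.
\item The functor $X\mapsto\Sigma X(1)$ preserves $\C_a$.
\item The cone of a map in $\C_a$ lies in $\C_{a+1}$.
\end{itemize}

\begin{lem}\label{bc}
For $a\le m$, base change is an equivalence $\C_a(A)\simeq\C_a(P_mA)$.
\end{lem}

\begin{proof}
For $Y$ connective, the fiber of $Y\to P_mA\otimes_AY$ is $(m+1)$-connective. So base change is fully faithful by (\ref{van}). It is essentially surjective by induction on the filtration, since attaching maps lift.
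\end{proof}

\begin{lem}\label{real}
Let $Y\in\C_a(\nu R)$ and let $X$ be an $a$-connective $\nu R$-module. Then realization is a bijection $[X,Y]\cong\Hom_{D(R)}(|X|,|Y|)$.
\end{lem}

\begin{proof}
The right adjoint of realization takes an $R$-module to the constant filtered module. Let $Z$ be the cofiber of the unit of this adjunction at $Y$. If $Y$ is free, then $Z^w=\tau_{\le w-1}|Y|$, so $H_sZ=0$ for $s\ge0$. For $Y\in\C_a$ it follows that $H_sZ=0$ for $s\ge a$. Hence $[X,Z]=[X,\Sigma^{-1}Z]=0$.
\end{proof}

\begin{lem}\label{ret}
If $\dim R\le g$, then every $R$-module is a retract of $|X|$ for some $X\in\C_g(\nu R)$.
\end{lem}

\begin{proof}
Let $0=M_{-1}\to M_0\to\cdots\to M_g$ be a filtration with free quotients. We lift it by induction, starting from a free module $X_0$ with $|X_0|=M_0$. Suppose that $M_{i-1}=|X_{i-1}|$ with $X_{i-1}\in\C_{i-1}$. The module $M_i$ is the cone of a map $|\Sigma^{i-1}E|\to M_{i-1}$ with $E$ a free $\nu R$-module. This map lifts by Lemma \ref{real}, and the cone $X_i$ of a lift lies in $\C_i$.
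\end{proof}

\begin{proof}[Proof of Theorem \ref{rec}]
Put $a=4g+1$, so that $m=3a$. Lemma \ref{bc} gives an equivalence
$$\Phi\colon\C_m(\nu R)\simeq\C_m(S_mR)\simeq\C_m(S_mR')\simeq\C_m(\nu R'),$$
which restricts to an equivalence on each $\C_b$ with $b\le m$. Base change is exact and symmetric monoidal, and it commutes with weight shifts and with $t$. Hence $\Phi$ preserves all this structure, with its coherence isomorphisms, as long as the objects involved lie in $\C_m$.

\emph{The equivalence.} Let $\D(R)$ be the category whose objects are those of $\C_a(\nu R)$, with morphisms $\Hom_{D(R)}(|X|,|Y|)$. By Lemma \ref{real} these morphism sets are $[X(-a),Y]$. The identity is $t^a$. The composite of $f\colon X(-a)\to Y$ and $f'\colon Y(-a)\to Z$ is the unique $h\colon X(-a)\to Z$ such that
$$h\,t^a=f'\circ f(-a)\quad\text{in }[X(-2a),Z].$$
This description takes place inside $\C_m$, so $\Phi$ induces an additive equivalence $\D(R)\simeq\D(R')$.

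The category $D(R)$ has coproducts, so it is idempotent complete. By Lemma \ref{ret} it is the idempotent completion of $\D(R)$. The same holds for $R'$, and we obtain an equivalence
$$\bar\Phi\colon D(R)\simeq D(R'),\qquad \bar\Phi|X|=|\Phi X|\quad(X\in\C_a).$$
Since $\Phi$ commutes with $t$, we have
\begin{equation}\label{mor}
\bar\Phi|f|=|\Phi f|\quad\text{for }f\colon X(-k)\to Y,\quad X,Y\in\C_a,\quad 0\le k\le 2a.
\end{equation}
Below we use that a natural transformation extends uniquely to retracts of the objects on which it is defined.

\emph{The triangulation.} The functor $X\mapsto\Sigma X(1)$ realizes to suspension and commutes with $\Phi$. This gives a natural isomorphism $\bar\Phi\Sigma\cong\Sigma\bar\Phi$. For $X\in\C_{a-1}$ it agrees with the one induced by $\Phi\Sigma X\cong\Sigma\Phi X$, because $\Phi$ preserves $t\colon\Sigma X\to\Sigma X(1)$.

Let $X,Y\in\C_g$. A map $|X|\to|Y|$ is the realization of some $f\colon X(-g)\to Y$. The cofiber sequence of $f$ lies in $\C_{2g+1}\subset\C_a$, and $\Phi$ takes it to a cofiber sequence. By (\ref{mor}), $\bar\Phi$ takes the exact triangle on $|f|$ to an exact triangle.

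For an arbitrary map $h\colon M\to M'$, Lemma \ref{ret} shows that $h\oplus0$ is isomorphic to some $|f|$ as above. The exact triangle on $h$ is then a direct summand of that on $|f|$. Direct summands of exact triangles are exact, so $\bar\Phi$ is exact.

\emph{The smash product.} For $X,Y\in\C_{2g}$ the isomorphism $\Phi X\otimes\Phi Y\cong\Phi(X\otimes Y)$ realizes to an isomorphism
$$\bar\Phi|X|\wedge_{R'}\bar\Phi|Y|\cong\bar\Phi(|X|\wedge_R|Y|).$$
A pair of maps between realizations of objects of $\C_{2g}$ is represented by maps $X(-2g)\to X'$ and $Y(-2g)\to Y'$. Their tensor product has source $(X\otimes Y)(-4g)\in\C_{8g}$. So (\ref{mor}) shows that the isomorphism is natural for all such pairs, and it extends to $D(R)\times D(R)$. The associativity, symmetry and unit axioms may be checked on realizations of objects of $\C_g$, where they follow from those for $\Phi$.

Finally $\pi_wR=[\Sigma^w\nu R(w),\nu R]$, and on these groups $\Phi$ is the isomorphism induced on $H_0$ by $S_mR\simeq S_mR'$.
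\end{proof}

\section{Proof of Theorem \ref{fin}}\label{s6}

In this section all spectra are localized with coefficients in $\Lambda$. Let $k$ be the filtered ring which is $H\Lambda$ in weight $0$ and trivial in the other weights. Its modules are graded complexes of $\Lambda$-modules. A connective filtered spectrum $X$ is called \emph{small} if each $H_sX$ is concentrated in finitely many weights.

Put $A=\nu R$. There is a map of commutative algebras $A\to H_0A=\pi_*R\to k$. We write $L$ for cotangent complexes of commutative algebras in filtered spectra \cite[7.3--7.4]{HA}.

\begin{lem}\label{small}
The $k$-module $k\otimes_AL_A$ is small.
\end{lem}

\begin{proof}
In view of the cofiber sequence $k\otimes_AL_A\to L_{k/\mathbf 1}\to L_{k/A}$, it is enough to show that $L_{k/C}$ is small for $C=A$ and for $C=\mathbf 1$. In both cases $H_0C$ is a Noetherian graded ring and each $H_sC$ is a finitely generated module over it. Hence the $C$-module $k$ has a cell structure with finitely many cells in each dimension, and $k\otimes_Ck$ is small.

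Put $C_0=C$ and $C_{j+1}=k\otimes_{C_j}k$. For $j\ge1$ the cofiber $I_j$ of $k\to C_j$ is $j$-connective. It is small by induction, using the bar construction. Base change and transitivity give
$$k\otimes_{C_j}L_{C_j/k}\simeq L_{k/C_{j-1}}\simeq\Sigma^{j-1}L_{k/C}.$$
Since $I_j$ is $j$-connective, the canonical map $C_j\otimes_kI_j\to L_{C_j/k}$ has $2j$-connective fiber \cite[Theorem 7.4.3.12]{HA}. Therefore so does $I_j\to\Sigma^{j-1}L_{k/C}$. It follows that $H_sL_{k/C}\cong H_{s+j-1}I_j$ for $j>s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin}]
By Lemma \ref{small} we can take $N\ge0$ so large that:
\begin{itemize}
\item $H_s(k\otimes_AL_A)$ vanishes in weights $>N-m$ for all $s\le m+1$;
\item the algebra $\pi_*R$ is generated in degrees $\le N$.
\end{itemize}

Let $B=S_mR'$ and $B_n=S_m(\tau_{\le n}R')$. Then $B_n$ is obtained by applying $\tau_{\le n}$ to $B$ in each weight. In other words $(B_n)$ is the Postnikov tower of $B$ for the weightwise $t$-structure, which is also compatible with $\otimes$. So $B=\lim_nB_n$, and for $n\ge1$ the map $B_n\to B_{n-1}$ is a square-zero extension \cite[Corollary 7.4.1.28]{HA}. Its fiber $J_n$ is $\Sigma^nH\pi_nR'$ in weights $n-m\le w\le n$, and it is trivial in the other weights.

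The equivalence $f$ gives a map of commutative algebras $A\to B_N$. Suppose that it has been lifted to $B_{n-1}$, with $n>N$. The obstruction to lifting it to $B_n$ lies in $[L_A,\Sigma J_n]$.

The diagonal Postnikov filtration of the $A$-module $J_n$ has layers $\Sigma^sM_s$, $0\le s\le m$. Here $M_s$ is an $H_0A$-module concentrated in the single weight $n-s$, so it is a $k$-module. Since $\Lambda$ is a principal ideal domain,
$$[L_A,\Sigma^{s+1}M_s]\cong\Hom_\Lambda(H_{s+1}(k\otimes_AL_A),M_s)\oplus\Ext^1_\Lambda(H_s(k\otimes_AL_A),M_s),$$
where both terms are taken in weight $n-s>N-m$. They vanish by the choice of $N$. Hence all obstructions vanish, and we obtain a map $A\to B$.

On $H_0$ this map is a ring homomorphism $\pi_*R\to\pi_*R'$ which equals $f_*$ in degrees $\le N$. It is surjective, since $\pi_*R'\cong\pi_*R$ is generated in these degrees. In each degree it is a surjection between isomorphic finitely generated $\Lambda$-modules, so it is bijective. For $s\le m$, the map $t^s$ identifies $H_0$ with $H_s$ in both $A$ and $B$. So $A\to B$ is an isomorphism on these $H_s$, and it induces an equivalence $S_mR\simeq B$.
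\end{proof}

\section{Proof of Theorem \ref{post}}\label{s7}

The homotopy groups of the free algebra $T$ of Section \ref{s3} are finitely generated $\Z_p$-modules. For a map of spectra $T\to Q$ we write $Q/T$ for its cofiber.

\begin{lem}\label{count}
Let $(Q_j)$ be a family of commutative $T$-algebras such that each $Q_j/T$ is $1$-connective. Suppose that, for each $n$, the order of $\pi_n(Q_j/T)$ is finite and bounded independently of $j$. Then the $T$-algebras $\tau_{\le N}Q_j$ fall into finitely many equivalence classes. Each of them has only finitely many homotopy classes of $T$-algebra endomorphisms.
\end{lem}

\begin{proof}
Let $Q$ be one of the $Q_j$. We construct $T$-algebras
$$T=T_0\to T_1\to T_2\to\cdots\to Q$$
such that $T_n/T$ has finite homotopy groups and $Q/T_n$ is $(n+1)$-connective.

Given $T_n$, let $Z$ be the Moore spectrum with the finite group $G=\pi_{n+1}(Q/T_n)$ in degree $n$. Choose a map from $Z$ to the fiber of $T_n\to Q$ which is an isomorphism on $\pi_n$. Put
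$$T_{n+1}=T_n\wedge_{\Sym Z}\Sp,$$
where $\Sym$ is the free commutative algebra functor and $Z$ maps trivially to $\Sp$. This algebra maps to $Q$. The spectrum $T_{n+1}/T_n$ is filtered with quotients $T_n\wedge\Sym^i(\Sigma Z)$, $i\ge1$. These are $i(n+1)$-connective and have finite homotopy groups. Moreover $\pi_{n+1}(T_{n+1}/T_n)$ maps onto $G$. So $T_{n+1}$ has the required properties.

Suppose that only finitely many $T$-algebras $T_n$ occur as $j$ varies. The order of $G$ is at most
$$|\pi_{n+1}(Q/T)|\cdot|\pi_n(T_n/T)|,$$
so only finitely many $Z$ occur. For each of them $[Z,T_n]$ is finite, because $\pi_nT_n$ and $\pi_{n+1}T_n$ are finitely generated $\Z_p$-modules. So only finitely many $T_{n+1}$ occur. The first claim follows, since $\tau_{\le N}Q\simeq\tau_{\le N}T_{N+1}$.

Endomorphisms of $\tau_{\le N}Q$ are the same as $T$-algebra maps $T_{N+1}\to\tau_{\le N}Q$. The space of extensions of a given map from $T_n$ to $T_{n+1}$ is either empty or equivalent to the space of maps of spectra $\Sigma Z\to\tau_{\le N}Q$. The latter has finitely many components. This proves the second claim.
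\end{proof}

\begin{proof}[Proof of Theorem \ref{post}]
The kernel of $\pi_nT\to\pi_n\hat R_j$ is contained in the torsion subgroup of $\pi_nT$. By (\ref{theta}), its cokernel is a quotient of the finite group obtained from $\pi_n\hat R$ by killing the monomials in the $x_i$. On $\pi_0$ the map is bijective. So Lemma \ref{count} applies to the family $(\hat R_j)$.

Put $A_j=\tau_{\le N}\hat R_j$ and $A_W=\tau_{\le N}R_W$. Since $\psi^jF-1$ is surjective on homotopy groups, $A_j=(A_W)^{h(\psi^jF)}$. Since $T$ is free, a map of commutative $\Sp_p$-algebras $A_j\to A_{j'}$ is homotopic to a $T$-algebra map if and only if it takes each $\theta_j(x_i)$ to $\theta_{j'}(x_i)$.

The automorphism $\psi$ commutes with $\psi^jF$. So it induces an automorphism $\psi_j$ of $A_j$ with $\epsilon_j(\psi_j\wedge1)\simeq\psi\epsilon_j$. It multiplies $\theta_j(x_i)$ by $c^{d_i}$. Any two automorphisms with this last property differ by a $T$-algebra automorphism, so up to homotopy there are only finitely many of them.

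It follows that the pairs $(A_j,\psi_j)$, $j\ge0$, fall into finitely many classes. Hence there are $a<b$ and an equivalence of $T$-algebras $h\colon A_a\simeq A_b$ with $h\psi_a\simeq\psi_bh$ as maps of $\Sp_p$-algebras. Put $e=b-a$, and consider the $\Sp_W$-algebra automorphism
$$\gamma=\epsilon_b(h\wedge1)\epsilon_a^{-1}\colon A_W\To A_W.$$
By (\ref{theta}) and (\ref{eps}) it satisfies
$$\gamma\psi\simeq\psi\gamma,\qquad \gamma\psi^aF\simeq\psi^bF\gamma,\qquad \gamma_*(x_i)=u^{-ed_i}x_i.$$
The first two relations give $\gamma F\simeq\psi^eF\gamma$. For $j=ne$ we therefore have
$$\gamma^nF\simeq\psi^jF\gamma^n,\qquad\gamma^n_*(x_i)=\theta_j(x_i).$$
Any choice of homotopy in the first formula induces an equivalence of homotopy equalizers $A_0\simeq A_j$. By the second formula we may take it to be an equivalence of $T$-algebras.

This equivalence is then compatible with the maps to $\tau_{\le N}T[1/p]$. The Mayer--Vietoris sequence of $R_j$ breaks into short exact sequences, so
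$$\tau_{\le N}R_j\simeq A_j\times_{\tau_{\le N}T[1/p]}\tau_{\le N}R[1/p].$$
The theorem follows by taking pullbacks.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s8}

We need the following facts from \cite{Ma}. There are equivalences of $\tmf$-modules
$$\tmf_1(3)_{(2)}\simeq\tmf_{(2)}\wedge DA(1),\qquad \tmf_1(2)_{(3)}\simeq\tmf_{(3)}\wedge X_3,$$
where $DA(1)$ and $X_3$ are finite complexes with even cells. The left hand sides are $\tmf$-algebras whose homotopy rings are polynomial on two generators. Moreover $MU_*\tmf$ is a polynomial ring over $\Z$, and the stack presented by the Hopf algebroid $(MU_*\tmf,(MU\wedge MU)_*\tmf)$ is the stack of Weierstrass cubic curves.

\begin{lem}\label{exadm}
For $\Lambda\subset\Z_{(p)}$, the $\Lambda$-localizations of $ku$, $ko$ and $\tmf$ are admissible.
\end{lem}

\begin{proof}
Condition (1) of Definition \ref{adm} is classical for $ku$ and $ko$. For $\tmf$ see \cite{BR}; the rational generators are $c_4$ and $c_6$.

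We check (2). Let $R$ be one of the three integral spectra and let $q$ be a prime. There is an $R_{(q)}$-algebra $E$ with polynomial homotopy over $\Z_{(q)}$, and a finite complex $Y$ with even cells, such that $E\simeq R_{(q)}\wedge Y$ as modules. For $ko$ at $2$ this is Wood's equivalence $ku\simeq ko\wedge C\eta$. For $\tmf$ at $2$ and $3$ it was recalled above. In the remaining cases take $Y=\Sp$.

By the thick subcategory theorem \cite{HS}, the $q$-local sphere is a retract of a finite extension of suspensions of $Y$. So every $R_{(q)}$-module $M$ is a retract of an extension of a bounded number of suspensions of the $E$-module $M\wedge Y$. Since $E$ has finite dimension, and finite level over $R_{(q)}$, we get $\dim R_{(q)}<\infty$. The same argument with $E\wedge\Sp_W$, for $q=p$, gives $\dim R_W<\infty$.

The ring $\pi_*R[1/6]$ is polynomial over $\Z[1/6]$, and every $R$-module $M$ is the fiber of a map
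$$M_{(2)}\vee M_{(3)}\vee M[1/6]\To M_\Q\vee M_\Q.$$
Hence $\dim R<\infty$. Localization does not increase the dimension, so (2) holds for all $\Lambda$.

We check (4). The groups $MU_*ku$ and $MU_*\tmf$ are torsion free, and $MU_*ko$ is a summand of $MU_*ku$. By Landweber exactness $KU_0R$ is torsion free.

For (3) we use the Adams operation $\psi^\ell$. For $ku$ and $ko$ it is the connective cover of the usual automorphism of $p$-complete $K$-theory. Davies constructed $\psi^\ell$ as a commutative ring endomorphism of $p$-complete $\tmf$, acting on $\pi_{2n}\otimes\Q$ by $\ell^n$ \cite{Da}. It is an automorphism. Indeed, on each finitely generated free $\Z_p$-module $MU_n\hat R$ its eigenvalues are powers of $\ell$, so it is an $MU$-equivalence of connective spectra.
\end{proof}

\begin{lem}\label{exroots}
For each $Q$ in Theorem \ref{main}, the set $\U(Q)$ is finite and non-empty.
\end{lem}

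\begin{proof}
For $ku$ and $KU$, the ring $KU_0Q/p$ is the ring of continuous functions $\Z_p^\times\to\F_p$, on which the Adams operations act by translation. For $ko$ and $KO$ it is the subring of even functions; see \cite{AHS}. So $\U(Q)$ is $\{1\}$ or $\{\pm1\}$.

By the Conner--Floyd isomorphism and the description of $MU_*\tmf$, the set $\X(\tmf)$ consists of the isomorphism classes of Weierstrass cubics over $\bar\F_p$ equipped with an isomorphism between their formal group and $\hat{\mathbb G}_m$. The group $\Z_p^\times$ acts through the automorphisms of $\hat{\mathbb G}_m$. The subset $\X(\TMF)$ consists of the smooth cubics.

The orbits of $\Z_p^\times$ therefore correspond to the ordinary elliptic curves and, for $\tmf$, the nodal cubic. They are determined by their $j$-invariants in $\mathbb P^1(\bar\F_p)$. The stabilizers are finite, because these curves have finitely many automorphisms. An orbit is stable under $\sigma$ if and only if its $j$-invariant lies in $\mathbb P^1(\F_p)$. Each stable orbit contributes one coset of its stabilizer to $\U(Q)$, so $\U(Q)$ is finite. It is non-empty because there is an ordinary elliptic curve over $\F_p$.
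\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $Q=R[b^{-1}]$, where $R$ is the $\Lambda$-localization of $ku$, $ko$ or $\tmf$. Here $b$ is $1$, a Bott element, or a lift of $\Delta^{24}$. By Lemma \ref{exadm} the forms $R_j$ are defined.

We make three successive choices.
\begin{itemize}
\item By Proposition \ref{forms}, choose $g$ with $\dim R_j\le g$ for all $j$.
\item For this $g$, choose $N\ge d_1,\dots,d_r$ as in Theorem \ref{det}.
\item For this $N$, choose $e$ as in Theorem \ref{post}.
\end{itemize}
Let $j$ be a positive multiple of $e$. Since $\pi_*R_j\cong\pi_*R$, Theorems \ref{post} and \ref{det} give a tensor triangulated equivalence
$$\bar\Phi_j\colon D(R)\simeq D(R_j).$$
The induced isomorphism $\pi_*R\cong\pi_*R_j$ is compatible with the maps to $\pi_*R[1/p]\otimes\Q$, because this holds on the generators $x_i$. Let $b_j$ be the image of $b$, let $b_0=b$, and put
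$$Q_i=R_{ie}[b_{ie}^{-1}].$$

The category $D(R[b^{-1}])$ is the full subcategory of $D(R)$ on which $b$ acts invertibly. It inherits its triangulation and its smash product from $D(R)$, and its unit is the reflection of $R$ into this subcategory. The same holds for $R_j$ and $b_j$. So $\bar\Phi_{ie}$ restricts to a tensor triangulated equivalence $D(Q)\simeq D(Q_i)$. This proves (1).

By Proposition \ref{roots} we have $\U(Q_i)=c^{2ie}\,\U(Q)$. The set $\U(Q)$ is finite and non-empty by Lemma \ref{exroots}, and $c$ has infinite order in $\Z_p^\times$. Hence the sets $\U(Q_i)$ are pairwise distinct, and (2) follows from Lemma \ref{morita}.
\end{proof}

\end{document}
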